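\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{fact}[theo]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ques}[theo]{Question}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\MinVol}{MinVol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\s}{\mathsf s}

\title{Torus bundles and small minimal volumes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

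\begin{abstract}
The minimal volume of a closed manifold is the infimum of the volumes of its
metrics with $|K|\leq1$. In every dimension $n\geq10$, we construct manifolds
whose minimal volume is positive and arbitrarily small. This disproves
Gromov's gap conjecture. The examples come from collapsing torus bundles with
hyperbolic monodromy. We deduce that the minimal volumes of closed connected
$n$-manifolds are dense in $[0,\infty)$.

\smallskip\noindent\textsc{Résumé.}
En toute dimension $n\geq10$, on construit des variétés fermées de volume
minimal non nul et arbitrairement petit, ce qui réfute une conjecture de
Gromov. On en déduit que les volumes minimaux sont denses dans $[0,\infty[$.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected oriented manifold of dimension $n$. We write
$K(M,g)$ and $\inj(M,g)$ for the sectional curvature and the injectivity
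radius of a metric $g$. The minimal volume of $M$, introduced by M.~Gromov in
\cite{Gr82}, is
$$\MinVol(M)=\inf\{\Vol(M,g):\ |K(M,g)|\leq1\}.$$

With curvature and diameter bounded, the volume tends to zero exactly when the
injectivity radius does. B.~Colbois and G.~Courtois showed that small nonzero
eigenvalues of the Hodge Laplacian occur only in this situation \cite{CC90}.
P.~Jammes found that, for a principal $T^k$-bundle collapsing onto its base,
the volume is the quantity that matters \cite{Ja04}: the first nonzero
eigenvalue on $1$-forms is at least a constant times $\Vol^2$, although it can
be as small as $\inj^{2k}$. His lower bound comes from integrality. The
determinant of the Euler class is the volume of the fibre multiplied by the
covolume of a lattice of integral classes.

Integrality also gives the first lower bounds on the minimal volume, since a
nonzero characteristic number forces $\MinVol(M)\geq c(n)$. Likewise, by
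Gromov's isolation theorem, a small volume forces the simplicial volume to
vanish \cite{Gr82}. This leads to the following problem, in which the diameter
is no longer bounded. The positive answer is known as Gromov's gap conjecture,
or critical volume conjecture (see \cite{CR96}, \cite{Ro02}).

\begin{ques}\label{q1}
Is there a constant $\varepsilon(n)>0$ such that $\MinVol(M)<\varepsilon(n)$
implies $\MinVol(M)=0$?
\end{ques}

J.~Cheeger and M.~Gromov proved that a sufficiently collapsed manifold carries
an $F$-structure of positive rank, that is, a compatible system of local torus
actions \cite{CG90}. They also proved that the minimal volume vanishes if such
a structure is polarized \cite{CG86}. So there is a stronger form of
Question~\ref{q1}:

\begin{ques}\label{q2}
Does a metric with $|K|\leq1$ and volume less than $\varepsilon(n)$ force the
existence of a polarized $F$-structure of positive rank?
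\end{ques}

Both answers are positive for $n=2$ by the Gauss--Bonnet formula, for $n=3$ by
\cite{CG86} and \cite{CG90}, and for $n=4$ by a theorem of X.~Rong
\cite{Ro93}. J.~Cheeger and X.~Rong obtained a positive answer in every
dimension when the threshold may also depend on a bound for the diameter
\cite{CR96}. To our knowledge, the two questions were open for all $n\geq5$.

We prove two results. The first gives a negative answer to both questions. It
is obtained by collapsing torus bundles which are only locally principal.

\begin{theo}\label{th1}
For every $n\geq10$, there are constants $c,C>0$ and closed connected oriented
$n$-manifolds $M_N$, $N\geq1$, such that$$\frac cN\leq\MinVol(M_N)\leq\frac CN.$$
\end{theo}

\begin{coro}
For $n\geq10$, there are closed $n$-manifolds with $|K|\leq1$ and arbitrarily
small volume which admit no polarized $F$-structure of positive rank. In
particular, the threshold of \cite{CR96} cannot be independent of the
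diameter.
\end{coro}

\begin{rema}
By \cite{CC90}, none of the manifolds $M_N$ has small eigenvalues, in any
degree, along a sequence of metrics with bounded curvature and diameter.
\end{rema}

The second result shows that there is no gap anywhere.

\begin{theo}\label{th2}
For every $n\geq10$, the minimal volumes of closed connected oriented
$n$-manifolds form a dense subset of $[0,\infty)$.
\end{theo}

\begin{rema}
N.~Heuer and C.~Löh proved the analogue of Theorem~\ref{th2} for the
simplicial volume in dimension at least $4$, starting from integral homology
classes of small positive $\ell^1$-seminorm \cite{HL21}. This gives no small
minimal volumes: by the isolation theorem, the minimal volume is bounded below
whenever the simplicial volume is positive.
\end{rema}

\begin{rema}
Several ingredients have earlier sources. The lower bound is Gromov's estimate
for the product of a bounded class and a Pontryagin class \cite{Gr82}. The use
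of a line bundle with varying holonomy along the collapsing fibres goes back
to the $4$-manifold of \cite{CG86} which has an $F$-structure of positive rank
and nonzero signature. Section~\ref{bounded} uses classes of small seminorm,
as \cite{HL21} does, and Rokhlin towers were applied to simplicial volume by
R.~Sauer \cite{Sa09}. The new point is that the monodromy of a torus bundle
can act aperiodically on the torus of holonomies. A Rokhlin tower for this
action turns the divisibility of a homology class into a saving of volume.
\end{rema}

Our method uses a Pontryagin class of degree $8$ and a bounded class of degree
at least $2$. It leaves two cases unsettled.

\begin{ques}
Is there a gap in dimensions $5$ to $9$?
\end{ques}

\begin{ques}
Is there a gap among simply connected manifolds?
\end{ques}

Sections~\ref{topo} and~\ref{geom} describe the topology and the geometry of
the bundles we use. Section~\ref{bounded} recalls Gromov's estimate and
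constructs divisible homology classes detected by bounded cocycles.
Theorem~\ref{th1} is proved in Section~\ref{small}, and Theorem~\ref{th2} in
Section~\ref{dense}.

\section{Topology of torus bundles with hyperbolic monodromy}\label{topo}

Let $\T=\R^2/\Z^2$ and
$A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. This matrix is
symmetric, with eigenvalues $e^{\pm\lambda}$, where $0<\lambda<1$. For
$x\in\R^2$, let $x_\pm$ be the coordinates of $x$ in a positive orthonormal
basis of eigenvectors.

Consider the points
$(y,t,x,\phi)\in\R^2\times\R\times\T\times\R/\Z$ and the transformations
\begin{align*}
(y,t,x,\phi)&\mapsto(y+m,\ t,\ x,\ \phi-\langle m,x\rangle),\qquad m\in\Z^2,\\
(y,t,x,\phi)&\mapsto(Ay,\ t-1,\ A^{-1}x,\ \phi).
\end{align*}
Since $A$ is symmetric, they generate an action of $\Z^2\rtimes_A\Z$. Let
$P_0$ be the quotient. Forgetting $\phi$, and then $x$, gives fibrations
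$$P_0\longrightarrow W_0\longrightarrow S.$$
The first is a principal circle bundle and the second has fibre $\T$. The base
$S$ is the mapping torus of $A$ acting on $\T$. Its points are written
$[y,t]$, so that
\begin{equation}\label{mono}
[y,j]=[A^jy,0]\qquad(j\in\Z).
\end{equation}
The variable $y$ records the holonomy of the circle bundle along the fibre
$\T$.

The forms $dt$ and $\alpha_\pm=e^{\pm\lambda t}dy_\pm$ are well defined on
$S$. The forms $\eta_\pm=e^{\mp\lambda t}dx_\pm$ are well defined on $W_0$,
and $\vartheta=d\phi+\langle y,dx\rangle$ is a connection form on $P_0$. They
satisfy
\begin{equation}\label{struct}
d\eta_\pm=\mp\lambda\,dt\wedge\eta_\pm,\qquad
d\vartheta=\alpha_+\wedge\eta_++\alpha_-\wedge\eta_-.
\end{equation}
We also use the closed form $\mu=\alpha_+\wedge\alpha_-=dy_1\wedge dy_2$ on
$S$.

\begin{defi}
Let $Y$ be a closed connected oriented manifold and $\sigma:Y\to S$ a smooth
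map. Let $P\to W\to Y$ be the pullback of the fibrations above, and
$\mathcal L\to W$ the line bundle associated with $P$. We set
$$M(\sigma)=P\times_{S^1}\CP^2=\mathbb P(\mathcal L\oplus\C^2).$$
\end{defi}

This is a closed connected oriented manifold of dimension $\dim Y+6$. Classes
and forms will keep their names when pulled back along these fibrations.

Let $\s=p_1^2-2p_2$, a real characteristic class of degree $8$. It is the sum
of the fourth powers of the Pontryagin roots, so it is additive under direct
sums. We write $\s(M)$ for $\s(TM)$.

\begin{prop}\label{pont}
For every $z\in H^{\dim Y-2}(Y,\R)$, the manifold $M=M(\sigma)$ satisfies
$$\langle z\cup\s(M),[M]\rangle=-10\,\langle z\cup[\sigma^*\mu],[Y]\rangle.$$
\end{prop}

\begin{proof}
The forms $\eta_\pm$ trivialize the tangent bundle along the fibres of
$W\to Y$. Hence $TM\simeq TY\oplus\R^2\oplus T^v$, where $T^v$ is the tangent
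bundle along the fibres of $M\to W$. The class $z\cup\s(TY)$ vanishes for
degree reasons.

Put $e=c_1(\mathcal L)$ and $u=c_1(\mathcal O(1))$. The Euler sequence gives
$T^v\oplus\C\simeq\mathcal O(1)\otimes(\mathcal L\oplus\C^2)$. Therefore
$$u^2(u+e)=0,\qquad\s(T^v)=(u+e)^4+2u^4.$$
Integration along $\CP^2$ sends $1,u,u^2,u^3,u^4$ to $0,0,1,-e,e^2$. So it
sends $\s(T^v)$ to $(1-4+6+2)e^2=5e^2$.

Finally, $e$ is represented by $\pm d\vartheta$. By (\ref{struct}) we have
$(d\vartheta)^2=-2\,\sigma^*\mu\wedge dx_1\wedge dx_2$, whose integral along
$\T$ is $-2\sigma^*\mu$.
\end{proof}

\section{Geometry of torus bundles with hyperbolic monodromy}\label{geom}

We shall use the following consequence of Koszul's formula several times. If
the structure functions of an orthonormal frame, and their first derivatives
along the frame, are bounded at a point, then the curvature at that point is
bounded in terms of these bounds and of the dimension.

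\begin{prop}\label{metric}
Let $L\geq1$, and let $g_Y$ be a metric on $Y$ for which the quantities
\begin{equation}\label{hyp}
|K|,\quad|\sigma^*dt|,\quad|\nabla\sigma^*dt|,\quad
L|\sigma^*\alpha_\pm|,\quad L|\nabla\sigma^*\alpha_\pm|
\end{equation}
are at most $2$. Then $M(\sigma)$ has a metric $g$ such that
$M(\sigma)\to Y$ is a Riemannian submersion and
$$|K(M(\sigma),g)|\leq C,\qquad\Vol(M(\sigma),g)\leq CL^{-2}\Vol(Y,g_Y),$$
where $C$ depends only on the dimension.
\end{prop}

\begin{proof}
Give $P$ the metric $g_Y+L^{-2}(\eta_+^2+\eta_-^2)+\vartheta^2$. Its volume is
$L^{-2}\Vol(Y,g_Y)$.

Near a point of $Y$, choose an orthonormal coframe by radial parallel
transport. At the centre, its connection forms vanish and their first
derivatives are bounded by the curvature. Complete it with $L^{-1}\eta_\pm$
and $\vartheta$. By (\ref{struct}),
$$d(L^{-1}\eta_\pm)=\mp\lambda\,\sigma^*dt\wedge L^{-1}\eta_\pm,\qquad
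d\vartheta=\sum_\pm(L\sigma^*\alpha_\pm)\wedge(L^{-1}\eta_\pm).$$
All the structure functions are thus functions on $Y$. By the hypothesis, they
are bounded at the centre together with their first derivatives. So the
curvature of $P$ is bounded, and so is $|d\vartheta|$.

Now take the product of $P$ with the Fubini--Study metric of $\CP^2$, and give
$M(\sigma)$ the quotient metric. The Killing field $\zeta$ generating the
circle action has $|\zeta|\geq1$, and $|\nabla\zeta|$ is bounded. For
orthonormal horizontal vectors $X_1,X_2$, O'Neill's formula adds the bounded
term $3\langle\nabla_{X_1}\zeta,X_2\rangle^2/|\zeta|^2$ to the curvature. The
orbits have length at least $1$, which gives the bound on the volume.
\end{proof}

The base $Y$ will be assembled from products. The next lemma puts subsurfaces
of $\T$ in a form suitable for gluing.

\begin{lem}\label{collar}
Let $Q\subset\T$ be a compact subsurface. Suppose each boundary component is
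parametrized by $\tau\in\R/\ell\Z$ with speed in $(0,1]$, and let $r$ be the
distance to the boundary. There are a metric $h$ on $Q$ and a smooth
$2$-Lipschitz map $\kappa:(Q,h)\to\T$ such that:
\begin{enumerate}
\item near the boundary, $h=dr^2+d\tau^2$ and $\kappa(r,\tau)=(0,\tau)$;
\item $\area(Q,h)\leq2\area(Q)$ and
$\int_Q\kappa^*(dy_1\wedge dy_2)=\area(Q)$.
\end{enumerate}
\end{lem}

\begin{proof}
On a collar $r\leq\delta$, the flat metric is $dr^2+a(r,\tau)^2d\tau^2$, with
$0<a(0,\tau)\leq1$. Put $h=dr^2+\tilde a^2d\tau^2$, where $\tilde a$ is a
pointwise convex combination of $1$ and $a$, equal to $1$ near $r=0$ and to
$a$ near $r=\delta$. Put $\kappa(r,\tau)=(\rho(r),\tau)$, where $\rho=0$ near
$0$, $\rho(r)=r$ near $\delta$, and $0\leq\rho'\leq2$. Outside the collar,
keep the flat metric and the inclusion.

For small $\delta$ we have
$a(\rho(r),\tau)\leq2\min(1,a(r,\tau))\leq2\tilde a(r,\tau)$, so $\kappa$ is
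$2$-Lipschitz. The area changes by $O(\delta)$. The last equality holds
because $\kappa$ is homotopic to the inclusion relative to the boundary.
\end{proof}

\section{Bounded classes and minimal volume}\label{bounded}

By a bounded $d$-cocycle on a group $\Gamma$, we mean a bounded alternating
homogeneous cocycle $\beta:\Gamma^{d+1}\to\R$. It defines a class in
$H^d(B\Gamma,\R)$. Once $\beta$ is fixed, we set
$$I(M,f)=\langle f^*\beta\cup\s(M),[M]\rangle$$
for every closed oriented manifold $M$ of dimension $n=d+8$ and every map
$f:M\to B\Gamma$. This number is additive under disjoint unions and invariant
under oriented bordism over $B\Gamma$.

The following estimate is due to Gromov \cite[\S2]{Gr82}. We recall its proof.

\begin{prop}\label{gromov}
One has $|I(M,f)|\leq C(n)\,\|\beta\|_\infty\MinVol(M)$.
\end{prop}

\begin{proof}
Let $g$ be a metric with $|K|\leq1$. Let $\Pi=\pi_1(M)$, and let $\mathcal D$
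be a bounded Borel fundamental domain in the universal cover $\tilde M$. Take
a $1$-Lipschitz function $\chi\geq0$ equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$. For $\gamma\in\Pi$, put
$$\Psi_\gamma(x)=\int_{\gamma\mathcal D}\chi(\dist(x,x'))\,dx'\Big/
\int_{\tilde M}\chi(\dist(x,x'))\,dx'.$$
This is a locally finite equivariant partition of unity. The local Lipschitz
constant of $\Psi:\tilde M\to\ell^1(\Pi)$ at $x$ is at most
$2\Vol B(x,2)/\Vol B(x,1)$. By the Bishop--Gromov inequality, it is bounded in
terms of $n$. After mollifying with the exponential map at a small scale, we
may assume that $\Psi$ is smooth, at the cost of doubling this bound.

The form
$$\omega=\sum_{\gamma_0,\dots,\gamma_d}\beta(f_*\gamma_0,\dots,f_*\gamma_d)\,
\Psi_{\gamma_0}\,d\Psi_{\gamma_1}\wedge\dots\wedge d\Psi_{\gamma_d}$$
is the pullback by $\Psi$ of the Whitney form of the cocycle. It is closed and
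$\Pi$-invariant, and it represents $f^*\beta$ on $M$. Moreover
$|\omega|\leq C(n)\|\beta\|_\infty$. The Chern--Weil form of $\s(M)$ is
bounded in terms of $n$. Integrating the product of the two forms gives
$|I(M,f)|\leq C(n)\|\beta\|_\infty\Vol(M,g)$.
\end{proof}

We now show that the class of a fixed manifold can be made highly divisible
while remaining visible to a bounded cocycle.

\begin{prop}\label{divisible}
Let $d\in\{2,3\}$. There is a closed connected oriented hyperbolic
$d$-manifold $\Sigma$ with the following property. For every $N\geq1$, there
are a group $\Gamma$, a bounded $d$-cocycle $\beta$ on $\Gamma$ and two maps
$\iota,\Delta:\Sigma\to B\Gamma$ such that
$$\|\beta\|_\infty\leq\pi N,\qquad
\langle\beta,\iota_*[\Sigma]\rangle=\Vol(\Sigma),\qquad
\Delta_*[\Sigma]=N\iota_*[\Sigma]\ \text{ in }H_d(B\Gamma,\Z).$$
\end{prop}

\begin{proof}
For $d=2$, let $G$ be the orientation-preserving $(2,3,7)$ triangle group,
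which is perfect. Let $\Sigma$ be the quotient of $\mathbb H^2$ by a
torsion-free subgroup of finite index. For $d=3$, let $\Sigma$ be a hyperbolic
integral homology sphere and $G=\pi_1(\Sigma)$. In both cases
$\pi_1(\Sigma)\subset G\subset\mathrm{Isom}^+(\mathbb H^d)$, and
$H_j(G,\Z)=0$ for $0<j<d$.

Let $\Gamma=G^N\rtimes\Z/N$, where $\Z/N$ permutes the factors cyclically.
This group acts on $(\mathbb H^d)^N$. Fix a point $o$ of this product. Define
$\beta(\gamma_0,\dots,\gamma_d)$ as the sum, over the $N$ factors, of the
signed volume of the geodesic simplex spanned by the projections of
$\gamma_0o,\dots,\gamma_do$. This is an invariant alternating cocycle. Each
term is at most $\pi$ in absolute value.

Let $\iota_j$ be the inclusion of the $j$-th factor of $G^N$, let
$\iota=\iota_1$, and let $\Delta$ be the diagonal. Then
$\langle\beta,\iota_*[\Sigma]\rangle=\Vol(\Sigma)$. By the Künneth formula,
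$H_d(G^N,\Z)$ is the direct sum of the groups $H_d$ of the factors. Hence
$\Delta_*[\Sigma]=\sum_j\iota_{j*}[\Sigma]$. The maps $\iota_j$ are conjugate
in $\Gamma$, so all the terms of this sum have the same image in
$H_d(B\Gamma,\Z)$.
\end{proof}

\section{Small minimal volumes}\label{small}

We prove Theorem~\ref{th1} first for $n=d+8$ with $d\in\{2,3\}$. Fix $N$, and
take $\Sigma,\Gamma,\beta,\iota,\Delta$ from Proposition~\ref{divisible}. Let
$g_\Sigma$ be the hyperbolic metric. We choose successively a bordism, a
Rokhlin tower and a stretching factor $L$.

\subsection{The bordism}
In degrees at most $3$, oriented bordism coincides with integral homology. So
there are a compact connected oriented $(d+1)$-manifold $V$ and a map
$\varphi:V\to B\Gamma$ with
$$\partial V=\Sigma_*-\Sigma_0-\dots-\Sigma_{N-1}.$$
Here each component is a copy of $\Sigma$, and $\varphi$ equals $\Delta$ on
$\Sigma_*$ and $\iota$ on each $\Sigma_j$. Choose a smooth function
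$\theta:V\to[0,N]$ equal to $0$ near $\Sigma_*$ and to $j$ near $\Sigma_j$.

\begin{fact}\label{fV}
There are a number $R\geq1$ and a metric $g_V$ on $V$, which is a product near
the boundary, such that $|K|\leq2$, $|d\theta|\leq1$ and
$|\nabla d\theta|\leq1$. It induces $g_\Sigma$ on $\Sigma_*$ and
$R^2g_\Sigma$ on each $\Sigma_j$.
\end{fact}

\begin{proof}
Take any metric which is a product near the boundary and induces $g_\Sigma$ on
every component. Multiply it by a large constant $R^2$. Then attach to
$\Sigma_*$ a collar $dr^2+w(r)^2g_\Sigma$ on which $\theta=0$. Here $w$
decreases from $R$ to $1$, is constant near both ends, and satisfies
$|w'|,|w''|\leq1$.
\end{proof}

The number $R$ and the volume of $V$ may be very large. This will not matter.

\subsection{The tower}

\begin{fact}\label{ftower}
There are closed discs $D_1,\dots,D_\nu\subset\T$ such that the sets
$A^jD_i$, for $1\leq i\leq\nu$ and $0\leq j<N$, are pairwise disjoint, and
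such that the complement $E$ of their interiors has area at most $R^{-d}/N$.
\end{fact}

\begin{proof}
The map $A$ preserves area and has only countably many periodic points.
Rokhlin's lemma \cite{Ha56} therefore gives a measurable set $B$ such that
$B,AB,\dots,A^{N-1}B$ are disjoint and have total area as close to $1$ as we
wish. By regularity of the measure, we may take $B$ compact. The first $N$
iterates of a small open neighbourhood $U$ of $B$ are then disjoint too. By
Vitali's covering theorem, finitely many disjoint closed discs fill $U$ up to
an arbitrarily small area.
\end{proof}

The surface $E$ is connected, and
\begin{equation}\label{areas}
\area(E)+N\sum_i\area(D_i)=1.
\end{equation}
Choose $\ell$ large, and parametrize each $\partial D_i$ positively by a curve
$y_i:C_i=\R/\ell\Z\to\T$ of speed at most $e^{-\lambda N}$. The curves
$A^jy_i$ parametrize $\partial E$ with speed at most $1$.
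Lemma~\ref{collar} provides metrics and maps $(h_E,\kappa_E)$ on $E$ and
$(h_i,\kappa_i)$ on $D_i$.

\subsection{The manifold}
Let
$$Y=(E\times\Sigma)\ \cup\ \bigcup_i(C_i\times V)\ \cup\
\bigcup_i(D_i\times\Sigma).$$
We glue $C_i\times\Sigma_j$ to $\partial(A^jD_i)\times\Sigma$ by means of
$A^jy_i$, and $C_i\times\Sigma_*$ to $\partial D_i\times\Sigma$ by means of
$y_i$. The product orientations are compatible, so $Y$ is a closed connected
oriented manifold of dimension $d+2$.

We define maps $\sigma:Y\to S$ and $f:Y\to B\Gamma$, and metrics $g_L$ on $Y$,
by the following table.
$$\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c}
\text{piece}&\sigma&f&g_L\\ \hline
(y,v)\in E\times\Sigma&[\kappa_E(y),0]&\iota(v)&L^2h_E+R^2g_\Sigma\\
(\tau,v)\in C_i\times V&[y_i(\tau),\theta(v)]&\varphi(v)&L^2d\tau^2+g_V\\
(y,v)\in D_i\times\Sigma&[\kappa_i(y),0]&\Delta(v)&L^2h_i+g_\Sigma
\end{array}$$
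The formulas for $\sigma$ agree along the boundaries by (\ref{mono}), and they
do not depend on the normal coordinate near the boundaries. So $\sigma$ is
smooth. The metrics are products near the boundaries and induce the same
metrics on them. After rescaling the collar coordinates, they define a smooth
metric on $Y$.

Set $M_N=M(\sigma)$. This $n$-manifold does not depend on $L$. We still write
$f$ for the composition $M_N\to Y\to B\Gamma$.

\begin{fact}\label{flower}
One has $I(M_N,f)=-10\Vol(\Sigma)$.
\end{fact}

\begin{proof}
The image of $\varphi$ lies in a finite subcomplex of $B\Gamma$, which we
replace by a homotopy equivalent open subset of a Euclidean space. We can then
take $\iota$, $\Delta$ and $\varphi$ smooth, with $\varphi$ independent of the
normal coordinate near $\partial V$. We can also represent $\beta$ by a closed
form $\omega$.

On $C_i\times V$, the coordinate $y$ of $\sigma$ depends only on $\tau$, so
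$\sigma^*\mu=0$. On the other pieces we use Lemma~\ref{collar} and
Proposition~\ref{divisible}. With (\ref{areas}), this gives
$$\int_Yf^*\omega\wedge\sigma^*\mu
=\area(E)\Vol(\Sigma)+\sum_i\area(D_i)\,N\Vol(\Sigma)=\Vol(\Sigma).$$
The result follows from Proposition~\ref{pont}.
\end{proof}

\begin{fact}\label{fupper}
The manifold $M_N$ has a sequence of metrics with $|K|\leq1$ and volume at
most $C/N$, whose injectivity radius tends to zero. The constant $C$ does not
depend on $N$.
\end{fact}

\begin{proof}
We check that the quantities (\ref{hyp}) are at most $2$ for $g_L$ when $L$ is
large. The surfaces $(E,L^2h_E)$ and $(D_i,L^2h_i)$ have curvature
$O(L^{-2})$, so $|K|\leq2$ on every piece.

On $E\times\Sigma$ and $D_i\times\Sigma$ we have $\sigma^*dt=0$. The forms
$L\sigma^*\alpha_\pm$ have norm at most $2$, because $\kappa_E$ and $\kappa_i$
are $2$-Lipschitz. Their covariant derivatives are $O(L^{-1})$.

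On $C_i\times V$ we have $\sigma^*dt=d\theta$, which is controlled by
Fact~\ref{fV}, and
$$L\sigma^*\alpha_\pm=e^{\pm\lambda\theta}\,(y_i')_\pm\,L\,d\tau.$$
This form has norm at most $1$, by the choice of the speed of $y_i$. Its
covariant derivative has norm at most $\lambda+O(L^{-1})$.

By Lemma~\ref{collar}, Fact~\ref{ftower} and (\ref{areas}),
\begin{align*}
L^{-2}\Vol(Y,g_L)
&\leq2\Vol(\Sigma)\Big(R^d\area(E)+\sum_i\area(D_i)\Big)
+\frac{\nu\ell\Vol(V,g_V)}L\\
&\leq\frac{4\Vol(\Sigma)+1}N
\end{align*}
for $L$ large. We apply Proposition~\ref{metric} and rescale by a constant
depending only on $n$.

The diameter of $(Y,g_L)$ tends to infinity with $L$, hence so does that of
$M_N$. As the curvature and the volume stay bounded, the injectivity radius
tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
For $n=10$ and $n=11$, the upper bound is Fact~\ref{fupper}.
Proposition~\ref{gromov} and Fact~\ref{flower} give
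$$10\Vol(\Sigma)\leq C(n)\,\pi N\MinVol(M_N),$$
which is the lower bound.

For $n\geq12$, multiply the $10$-dimensional examples by a fixed closed
oriented hyperbolic manifold $H$ of dimension $n-10$. Replace $\Gamma$ by
$\Gamma\times\pi_1(H)$. Replace $\beta$ by the alternation of its cup product
with the volume cocycle of $H$, which is bounded since $\dim H\geq2$. The new
cocycle has norm at most a constant times $N$. The invariant $I$ is multiplied
by $\pm\Vol(H)$, because the product of $\s(H)$ with the volume class of $H$
is zero. Fact~\ref{fupper} holds for the product metrics, and we conclude as
before.
\end{proof}

\begin{rema}
Without the tower, one would take $Y=\T\times\Sigma$, which gives the same
value of $I$ with a volume of order $1$. The monodromy identifies the $N$
discs $A^jD_i$ with a single one. The relation
$\Delta_*[\Sigma]=N\iota_*[\Sigma]$ then replaces the $N$ copies of $\Sigma$
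above this disc by a single copy. The bordism $V$ costs nothing in the limit:
only one direction is stretched on $C_i\times V$, while the fibre shrinks in
two directions.
\end{rema}

\section{Density of minimal volumes}\label{dense}

\subsection{Joining two manifolds through their thin parts}
A connected sum costs a definite amount of volume. We show that two manifolds
with very small injectivity radius can be joined at an arbitrarily small cost.

\begin{prop}\label{join}
Let $n\geq4$. Let $(M_i,g_i)$ and $(M_i',g_i')$ be two sequences of closed
connected oriented $n$-manifolds, equipped with maps to $B\Gamma$. Suppose
that they have $|K|\leq1$, that their volumes are at most $v$ and $v'$
respectively, and that their injectivity radii tend to zero. Suppose also that
none of them admits a flat metric.

Then, for every $\varepsilon>0$ and $j\geq1$, there is a closed connected
oriented manifold $M''$, bordant over $B\Gamma$ to $M_i\sqcup M_i'$ for some
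$i$, such that
$$b_1(M'')\geq j,\qquad\MinVol(M'')\leq v+v'+\varepsilon.$$
\end{prop}

We describe the constructions on $M_i$; the same ones are made on $M_i'$. We
pass to subsequences freely, and $C$ denotes constants depending only on $n$.

Let $\ell_i=\inj(M_i,g_i)$, attained at $p_i$. By the $C^{1,\alpha}$
compactness theorem \cite{Pe87}, the pointed manifolds
$(M_i,\ell_i^{-2}g_i,p_i)$ converge in the $C^1$ topology to a complete flat
manifold $X$. It contains a closed geodesic, and it is not compact since the
$M_i$ admit no flat metric. By Bieberbach's theorem \cite[Chapter~3]{Wo},
$$X=(\R^k\times\R^m)/\Lambda,\qquad k,m\geq1,$$
where $\Lambda$ acts freely and cocompactly on $\R^k$, and linearly on $\R^m$.
Let $r$ be the distance to $\R^k/\Lambda$, in $X$ or in a rescaled copy of
$X$.

We need two standard estimates. The first is the inequality of Cheeger, Gromov
and Taylor \cite[Theorem~4.3]{CGT82}, in the form
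\begin{equation}\label{cgt}
\Vol B(p_i,s)\leq C\ell_i\,s^{n-1}\qquad(0<s\leq1).
\end{equation}
With the Bishop--Gromov inequality, it implies that $\Vol B(p_i,s)\to0$ for
every fixed $s$.

The second is that, for $0<s\leq1$, there is a smooth function $\rho_s$ on
$M_i$ with
\begin{equation}\label{smooth}
|\rho_s-\dist(p_i,\cdot)|\leq s/10,\qquad|\nabla\rho_s|\leq C,\qquad
|\nabla^2\rho_s|\leq C/s.
\end{equation}
To obtain it, average $\dist(p_i,\exp_x\cdot)$ over the ball of radius $s/10$
in $T_xM_i$, using a radial bump function and the pulled-back volume. The
bounds follow from the Hessian comparison theorem for the pulled-back metric.

\begin{fact}\label{fblow}
Let $R$ be sufficiently large. For large $i$, one can change $g_i$ inside
$B(p_i,1)$ so that this set has curvature $|K|\leq C$ and volume at most
$C/R$, and contains an isometric copy of the tube $\{r\leq1/5\}$ of a rescaled
copy of $X$.
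\end{fact}

\begin{proof}
By (\ref{smooth}), there are cutoff functions $\chi_q$, equal to $1$ on
$B(p_i,2^{-q})$ and supported in $B(p_i,2^{1-q})$, with
$|\nabla\chi_q|\leq C2^q$ and $|\nabla^2\chi_q|\leq C4^q$. Choose $J$ such
that $1/(2R)<2^J\ell_i\leq1/R$, and put
$$\Phi=1+\sum_{q=1}^J2^q\chi_q.$$
Then $|\nabla\Phi|\leq C\Phi^2$ and $|\nabla^2\Phi|\leq C\Phi^3$, so
$\Phi^2g_i$ has $|K|\leq C$. By (\ref{cgt}), the new volume of $B(p_i,1)$ is
at most
$$C\sum_{q=1}^J2^{qn}\,\ell_i\,2^{-q(n-1)}\leq C2^J\ell_i\leq C/R.$$

On $B(p_i,R\ell_i)$ the function $\Phi$ is constant, and
$1/(2R)\leq\Phi\ell_i\leq2/R$. So the new metric on this ball converges in
$C^1$ to a ball of radius at least $1/2$ in a rescaled copy of $X$. For $R$
large, this ball contains $\{r\leq1/4\}$.

We interpolate linearly with the flat metric, using a fixed cutoff in
$1/5\leq r\leq1/4$. Second derivatives of the metric enter the curvature
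tensor of type $(0,4)$ linearly, with constant coefficients. The $C^1$
convergence therefore keeps the curvature bounded for large $i$.
\end{proof}

\begin{fact}\label{forbit}
There is a nonzero subspace $\mathcal V\subset\R^k$, invariant under the
linear parts of $\Lambda$, with the following property. The closure $H$ of the
group generated by $\Lambda$ and by the translations along $\mathcal V$ has
orbits of codimension at least $2$ in $\R^n$.
\end{fact}

\begin{proof}
If $k=1$, take $\mathcal V=\R$. If $k\geq2$, we use the theorem of G.~Hiss and
A.~Szczepański \cite{HS91}: the holonomy representation of a closed flat
manifold of dimension at least $2$ is reducible over $\mathbb Q$. It provides
an invariant rational subspace with $1\leq\dim\mathcal V\leq k/2$.

The elements of $\Lambda$ acting on $\R^k$ by translations form an abelian
subgroup of finite index. Since $\mathcal V$ is rational, the identity
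component of $H$ lies in the product of $\mathcal V$ with a torus of
$\mathrm{SO}(m)$. The orbits thus have dimension at most
$\dim\mathcal V+m/2$. Their codimension is at least $(n-1)/2$, hence at
least~$2$.
\end{proof}

The subspace $\mathcal V$ defines a parallel distribution on $X$, along which
$r$ is constant. The group $H$ acts properly and preserves $r$, and it is
generated by $\Lambda$ and its identity component. A tubular neighbourhood of
a principal orbit of $H$ therefore projects to an open set
$$F\times D^e\subset T:=\{r\leq1/10\},\qquad e\geq2,$$
where $F$ is closed and connected and $\mathcal V$ is tangent to $F$.

\begin{proof}[Proof of Proposition~\ref{join}]
Fix $R$ large and apply Fact~\ref{fblow} to both sequences.

\emph{The surgery.}
By interpolation among $H$-invariant metrics, make the metric of $F\times D^e$
a product over a smaller disc. Replace this disc by its connected sum with
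$j+1$ copies of $S^1\times S^{e-1}$. Choose the metric so that the last
summand contains a Riemannian product $S^1\times D^{e-1}$, with $S^1$ of
length $1$. The translations along $\mathcal V$ are still local isometries.

On $F\times S^1\times D^{e-1}$, let $\mathcal W$ be the direction of $S^1$.
Choose two functions $(a_{\mathcal V},a_{\mathcal W})$ with values in $[0,1]$
and with maximum equal to $1$ at every point. We require that they depend only
on the factor $D^{e-1}$, that they equal $(0,1)$ near
$F\times S^1\times\{0\}$, and that they equal $(1,0)$ outside a compact subset
of $F\times S^1\times D^{e-1}$. Do the same in the tube $T'$ of $M_i'$.

On each side, the region where these functions equal $(0,1)$ contains the
product of $S^1$ with an $(n-1)$-ball. Join the two sides by taking the
connected sum of these balls, multiplied by $S^1$, with a product metric. This
replaces $T\sqcup T'$ by a compact Riemannian manifold $(Z,\bar g)$, and
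$M_i\sqcup M_i'$ by a connected oriented manifold $M''$.

The first $j$ handles contain disjoint hypersurfaces $F\times S^{e-1}$ whose
union does not separate $M''$. Hence $b_1(M'')\geq j$.

After a homotopy, the map to $B\Gamma$ factors through $F$ on $F\times D^e$.
It then extends over the trace of the first operation, which is the product of
$F$ with a sequence of $0$-surgeries. After another homotopy, it is constant
on the two products of $S^1$ with a ball. So it extends over the trace of the
second operation as well. Thus $M''$ is bordant to $M_i\sqcup M_i'$ over
$B\Gamma$.

\emph{Collapsing $Z$.}
We use the construction of \cite[\S3]{CG86}. For small $\delta>0$, multiply
the lengths of $\bar g$ by $\delta^{(n+1)a_{\mathcal V}}$ along $\mathcal V$
and by $\delta^{(n+1)a_{\mathcal W}}$ along $\mathcal W$, on both sides. Then
multiply all lengths by $\delta^{-1}$. The resulting metric $\bar g_\delta$
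has volume at most $\delta\Vol(Z,\bar g)$.

The two distributions are orthogonal where both are used. They are locally
spanned by commuting Killing fields which preserve $a_{\mathcal V}$ and
$a_{\mathcal W}$. Take adapted orthonormal frames invariant under these
fields. The frame vectors tangent to $\mathcal V\oplus\mathcal W$ commute with
each other, and the bracket with any frame vector preserves each of the two
distributions. After the rescaling, the structure functions are therefore
$O(\delta|\log\delta|)$ and their derivatives are $O(\delta^2\log^2\delta)$.
So the curvature of $\bar g_\delta$ tends to zero with $\delta$.

Near $\partial T$, we have
$\bar g_\delta=\delta^{-2}g_{\mathcal V^\perp}+\delta^{2n}g_{\mathcal V}$. On
the flat region $1/10\leq r\leq1/5$, we extend it by
$$u^{-2}g_{\mathcal V^\perp}+u^{2n}g_{\mathcal V},\qquad
u=\delta+(1-\delta)u_0(r).$$
Here $u_0$ is a fixed function with values in $[0,1]$, equal to $0$ near
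$1/10$ and to $1$ near $1/5$. This change does not increase the volume. In the
frame obtained by rescaling a parallel adapted frame, the structure functions
are bounded by $C|\nabla u|$ and their derivatives by $Cu|\nabla^2u|$. So
$|K|\leq C$ on this region. We do the same near $\partial T'$.

\emph{Normalizing the curvature.}
For small $\delta$, we have obtained a metric on $M''$ with the following
properties, where $C_1\geq1$ depends only on $n$. On the region $\mathcal B$
which replaces the two unit balls, it has $|K|\leq C_1$ and volume at most
$C_1/R$. Elsewhere it equals $g_i$ or $g_i'$.

Let $0<\xi<1$. Using the functions $\rho_1$ of (\ref{smooth}), choose a
function $\psi$ with values in $[0,\frac12\log C_1]$ and with
$|\nabla\psi|,|\nabla^2\psi|\leq\xi$. We take it equal to $\frac12\log C_1$ on
$\mathcal B$, and equal to zero outside the balls of some radius $s(n,\xi)$
about $p_i$ and $p_i'$. Multiply the metric by $e^{2\psi}$. Its curvature
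then satisfies $|K|\leq1+C\xi$ everywhere. By (\ref{cgt}), as $i\to\infty$,
$$\MinVol(M'')\leq(1+C\xi)^{n/2}\big(v+v'+C_1^{n/2+1}/R+o(1)\big).$$
It remains to take $\xi$ small, $R$ large, and then $i$ large.
\end{proof}

\subsection{Proof of Theorem~\ref{th2}}
Suppose that an interval $(a,b)$, with $0\leq a<b$, contains no minimal volume
of a closed connected oriented $n$-manifold. Put $\varepsilon=(b-a)/4$. Fix
$N$ so large that the metrics of Fact~\ref{fupper} on $M_N$ have volume at
most $\varepsilon$. Fix the corresponding group $\Gamma$ and cocycle $\beta$,
and let $I_0=I(M_N,f)\neq0$.

\begin{fact}
For every $q\geq1$, there is a sequence of closed connected oriented
Riemannian $n$-manifolds over $B\Gamma$ with $I=qI_0$, $|K|\leq1$ and volume
at most $a+\varepsilon$, whose injectivity radius tends to zero.
\end{fact}

\begin{proof}
For $q=1$, this is Fact~\ref{fupper}. Suppose it holds for $q$. By
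Proposition~\ref{gromov}, a manifold with $I\neq0$ admits no flat metric. So
we may apply Proposition~\ref{join} to the sequence for $q$ and to the
sequence of metrics on $M_N$. For every $j$, it gives a manifold $M_j''$ with
$$I=(q+1)I_0,\qquad b_1(M_j'')\geq j,\qquad
\MinVol(M_j'')\leq a+3\varepsilon<b.$$
By the assumption on $(a,b)$, we have in fact $\MinVol(M_j'')\leq a$. Choose a
metric on $M_j''$ with $|K|\leq1$ and volume at most $a+\varepsilon$.

If the injectivity radii were bounded below along a subsequence, the diameters
would be bounded. Cheeger's finiteness theorem \cite{Ch70} would then bound
$b_1(M_j'')$, which is impossible. So the injectivity radii tend to zero.
\end{proof}

Proposition~\ref{gromov} now gives
$q|I_0|\leq C(n)\|\beta\|_\infty(a+\varepsilon)$ for every $q\geq1$. This
contradiction proves Theorem~\ref{th2}.\qed

\end{document}
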